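\documentclass[11pt,reqno]{amsart}
\usepackage[margin=2.6cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[shortlabels]{enumitem}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\Prob}{\mathbb P}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\cT}{\mathcal T}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\eps}{\varepsilon}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\kn}[1]{[\![#1]\!]}
\newcommand{\Uf}{U^{\rm f}}

\title[Landau damping in a random magnetic field]{A weak random magnetic field gives nonlinear Landau damping in Sobolev spaces on the 3D torus}
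\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the Vlasov--Poisson system on $\T^3\times\R^3$ in a spatially uniform magnetic field that fluctuates randomly about a constant $B_0$, possibly zero. The fluctuation may be white or smooth in time, and its amplitude is arbitrary. We prove that, for almost every realization, all small Sobolev perturbations of a Maxwellian undergo nonlinear Landau damping. There are no collisions, and no Gevrey regularity is required. The Bernstein modes, which persist in a constant field, are damped too. The fluctuation turns each velocity frequency into a transient random walk, whose Green function cancels the derivative lost in a plasma echo. The proof combines a bounded Poisson correction for this walk with conditional estimates for the density.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Formulation of the problem}
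Collisionless Landau damping on a torus has two known obstructions. Plasma echoes have confined the nonlinear theory to Gevrey data, and a constant magnetic field leaves the modes perpendicular to it undamped. This paper shows that an arbitrarily weak fluctuation of the magnetic field removes both.

On $\T^3_x\times\R^3_v$, with $\T=\R/2\pi\Z$, consider
\begin{equation}\label{eq:VP}
\left\{\begin{aligned}
&\partial_tF+v\cdot\nabla_xF+\bigl(E+v\times B(t)\bigr)\cdot\nabla_vF=0,\\
&E=-\nabla_x\Phi,\qquad-\Delta_x\Phi=\kappa\varrho,\qquad\varrho=\int_{\R^3}F\dd v-1.
\end{aligned}\right.
\end{equation}
The field $B(t)$ is prescribed. The model is electrostatic, so the electric field induced by the variation of $B$ is neglected. We write $F=\mu(v)+f$, where $\mu$ is a Schwartz probability density such that
\begin{equation}\label{eq:mu}
\nabla\mu=-v\varphi^2\ \text{ for a real radial Schwartz function }\varphi,\qquad\kappa\|\varphi\|_{L^2}^2>-1.
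\end{equation}
For the Maxwellian $\mu=(2\pi)^{-3/2}e^{-|v|^2/2}$ we have $\varphi=\sqrt\mu$. Then \eqref{eq:mu} allows every plasma ($\kappa>0$) and every gravitating system below the Jeans length ($-1<\kappa<0$).

The magnetic force rotates velocities. Define $R(t)\in SO(3)$ and $A(t)$ by
\begin{equation}\label{eq:R}
\dot Rv=(Rv)\times B(t),\qquad R(0)=I,\qquad A(t)=\int_0^tR(s)\dd s.
\end{equation}
Since $\mu$ is radial, the profile $g(t,x,v)=f(t,x+A(t)v,R(t)v)$ solves
\begin{equation}\label{eq:profile}
\partial_tg+R^TE(t,x+Av)\cdot(\nabla_v-A^T\nabla_x)(g+\mu)=0,\qquad g(0)=f_{\rm in}.
\end{equation}
This equation makes sense for any continuous path $R$, and we use it to define solutions. We call a random continuous path $R:[0,\infty)\to SO(3)$ with $R(0)=I$ \emph{admissible} if the following hold.
\begin{enumerate}[(H1)]
\item The pieces $R_n(t)=R(n+t)R(n)^T$, $0\le t\le1$, $n=0,1,\dots$, are independent and identically distributed.
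\item There are $B_0\in\R^3$ and a set $\mathcal B\subset C([0,1];\R^3)$, with dense span in $L^2$, with the following property. For each $\beta\in\mathcal B$ and all sufficiently small $|\lambda|$, the solution of \eqref{eq:R} with $B=B_0+\lambda\beta$ lies in the support of the law of $R_0$ on $C([0,1];SO(3))$.
\end{enumerate}

Here are two examples, in which $B_0\in\R^3$ and $\sigma>0$ are arbitrary. The first is
\begin{equation}\label{eq:white}
B(t)\dd t=B_0\dd t+\sigma\circ\mathrm dW_t,
\end{equation}
with $W$ a Brownian motion in $\R^3$. It adds the Stratonovich transport noise $\sigma(v\times\circ\,\mathrm dW_t)\cdot\nabla_vF$ to the equation, and (H2) follows from the support theorem \cite{SV}. The second is
\begin{equation}\label{eq:smooth}
B(t)=B_0+\sigma\sum_{n\ge0}\sum_{j\ge1}\gamma_{n,j}\,\beta_j(t-n).
\end{equation}
Here the $\gamma_{n,j}$ are independent and uniform on $[-1,1]$, and the functions $\beta_j\in C_c^\infty((0,1);\R^3)$ have dense span in $L^2$ and satisfy $\|\beta_j\|_{C^j}\le2^{-j}$. Condition (H2) holds because $R_0$ depends continuously on $(\gamma_{0,j})_j$, whose law has full support in $[-1,1]^{\mathbb N}$. Every realization of \eqref{eq:smooth} is smooth, with $\|B-B_0\|_{C^m}\le C_m\sigma$ for all $m$. The magnetic force does no work and preserves phase volume, so neither example introduces dissipation.

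\subsection{Related literature}\leavevmode\par
\texttt{(I) Landau damping and echoes.}
Mouhot and Villani \cite{MV} proved nonlinear Landau damping on the torus for analytic and certain Gevrey data. Bedrossian, Masmoudi and Mouhot \cite{BMM} and Grenier, Nguyen and Rodnianski \cite{GNR} treated all Gevrey indices below $3$, and Ionescu, Pausader, Wang and Widmayer \cite{IPWW} reached the index $3$. In finite regularity, Lin and Zeng \cite{LZ} found undamped waves in low Sobolev spaces. Bedrossian \cite{B21} constructed arbitrarily long echo chains in every Sobolev space. His result excludes a general Sobolev version of \cite{MV} for gravitation, and shows that an electrostatic version needs some additional non-resonance mechanism.

Sobolev damping is known when such a mechanism is present. It may be an interaction with finitely many Fourier modes \cite{FR}, dispersion on $\R^3$ with screening \cite{BMM18,HNR}, or collisions \cite{B17,CLN}. The closest of these results is \cite{BMM18}, where echoes are weak because collinear frequencies are rare in $\R^3$. We know of no earlier result for an open set of Sobolev data for the collisionless Coulomb system on a torus.

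\texttt{(II) Magnetized plasmas.}
For a constant field $B_0\neq0$, Bernstein \cite{Ber} found undamped oscillations at the wave vectors $k\perp B_0$. Bedrossian and Wang \cite{BW} described them rigorously for the linearized problem on $\T^3$, proved linear damping of the other modes, and studied weak collisions. Charles, Despr\'es, Rege and Weder \cite{CDRW} gave a spectral account of this Bernstein--Landau paradox. The obstruction persists at the nonlinear level; see Remark~\ref{rem:steady}.

\texttt{(III) Transport noise and stability.}
Strong transport noise can prevent blow-up in viscous fluids with high probability \cite{FL,Ag}. Our starting point is the work of Zhang \cite{Zh} on stratified Couette flow, in which a weak common noise mixes the oscillating modes that the background shear leaves unmixed. We apply this idea to the Bernstein modes. We also take two devices from that paper: estimating the response to a nonlinear source conditionally at the forcing time \cite[Lemma 4.2]{Zh}, and correcting an energy by a bounded solution of a Poisson equation for the random frequency characteristics \cite[Lemma 5.3]{Zh}. There the decay comes from viscosity, whereas here it comes from transience.

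Our linear analysis uses the Hilbert--Schmidt argument behind the stochastic RAGE theorem of Coti Zelati, Hairer and Villringer \cite{CHV}; see also Pillet \cite{Pi}. We remove a compact error as in Mourre's method \cite{Mo}, and our Lyapunov function is of Lamperti's type \cite{La}. The splitting into reaction and transport terms, with a growing top norm, follows \cite{BMM}.

\subsection{Main result}
Let $\av z=(1+|z|^2)^{1/2}$, and let $\cH^r$ be the space with norm
\[
\|g\|_r^2=\sum_{|\alpha|\le2}\|v^\alpha g\|_{H^r(\T^3\times\R^3)}^2.
\]
We write $\hat g(k,\eta)=(2\pi)^{-3}\iint e^{-ik\cdot x-i\eta\cdot v}g\dd x\dd v$ and $\hat\mu(\eta)=\int e^{-i\eta\cdot v}\mu\dd v$. The Fourier coefficients of $\varrho$ and $E$ are $\hat\varrho_k$ and $\hat E_k$, for $k\in\Z^3_*=\Z^3\setminus\{0\}$. Set
\[
X_k(t)=A(t)^Tk,\qquad Y_k(t,s)=X_k(t)-X_k(s),\qquad\Lambda_k(t)=\av{k,X_k(t)}.
\]

\begin{theorem}\label{thm:main}
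Assume \eqref{eq:mu}, let $R$ be admissible, and let $N\ge156$ be an integer. For almost every realization of $R$ there are $\eps_*>0$ and $C_*<\infty$ with the following property. For every real $f_{\rm in}\in\cH^N$ with
\[
\iint f_{\rm in}\dd x\dd v=0,\qquad\eps:=\|f_{\rm in}\|_N\le\eps_*,
\]
equation \eqref{eq:profile} has a unique global solution $g\in L^\infty_{\rm loc}([0,\infty);\cH^N)\cap C([0,\infty);\cH^{N-1})$, and the following hold for all $t\ge0$.
\begin{enumerate}[(i)]
\item \textup{\texttt{Stability of the profile.}} We have $\|g(t)\|_{N-36}\le C_*\eps$.
\item \textup{\texttt{Damping of every mode.}} For all $k\in\Z^3_*$, including $k\perp B_0$,
\[
|\hat\varrho_k(t)|\le C_*\eps\,\Lambda_k(t)^{-(N-36)},\qquad\|E(t)\|_{L^\infty}\le C_*\eps\av t^{-(N-39)/8}.
\]
\item \textup{\texttt{Scattering.}} There is $g_\infty\in\cH^{N-36}$ such that
\[
\|g(t)-g_\infty\|_r\le C_*\eps\av t^{-(N-36-r)/8},\qquad0\le r\le N-37.
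\]
\end{enumerate}
In particular, this applies to \eqref{eq:white} and \eqref{eq:smooth} for every $B_0\in\R^3$ and every $\sigma>0$.
\end{theorem}

\begin{remark}\label{rem:steady}
The conclusion fails for a constant field $B=be_3$, $b\ne0$, because of classical steady states. Let $\mu$ be the Maxwellian and $\kappa>0$. The quantities $|v|^2/2+\Phi(x_1)$ and $x_1+v_2/b$ are constant along trajectories. Hence
\[
F=\mu(v)e^{-\Phi(x_1)}\bigl(1+\eps\cos(x_1+v_2/b)\bigr)
\]
is stationary if $-\Phi''=\kappa\bigl[e^{-\Phi}(1+\eps e^{-1/(2b^2)}\cos x_1)-1\bigr]$. For small $\eps\ne0$, the implicit function theorem gives a smooth solution $\Phi=O(\eps)$, and it cannot be constant. Thus $\|F-\mu\|_N=O(\eps)$ for every $N$, while $E$ does not decay.
\end{remark}

\begin{remark}
The theorem makes no assertion for $B\equiv0$. The linear argument uses compactness and gives no rate for $\eps_*$ as $\sigma\to0$. The numbers $156$, $36$ and $8$ have not been optimized.
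\end{remark}

The exceptional null set and the constants do not depend on the datum. Fixing one good realization of \eqref{eq:smooth} therefore gives a deterministic statement.

\begin{corollary}
Assume \eqref{eq:mu} and let $N\ge156$. For every $B_0\in\R^3$, $m\ge0$ and $\delta>0$, there is a smooth field $B(t)$ with $\|B-B_0\|_{C^m([0,\infty))}\le\delta$ for which all sufficiently small mean-zero data in $\cH^N$ satisfy \textup{(i)--(iii)}.
\end{corollary}

\subsection{Difficulties and main ideas of the proof}
A wave of velocity frequency $\xi$ contributes to the density only when $\xi$ is near zero. The term $E\cdot\nabla_vf$ creates such a wave with an amplitude proportional to $|\xi|$. Without a magnetic field, $\xi$ moves on a straight line and may reach the origin with this large factor intact. This is the echo. The following steps show why the factor disappears on average.

\texttt{Step 1 (Transience of the frequencies).}
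The frequency now undergoes independent random rigid motions. Two Poisson equations remove their drift and anisotropy, and give a bounded Lyapunov function comparable to $\av\xi^{-1}$. The expected time that a wave started at $\xi$ spends near the origin is therefore $O(\av\xi^{-1})$.

\texttt{Step 2 (The linear response).}
The linear Volterra equation is not a convolution, and at low wave numbers it is not a small perturbation. The conserved free energy turns it into a unitary flow with a rank-two interaction. The Lyapunov function, used as an energy weight, decreases up to a compact error. This error averages out because no state is trapped.

\texttt{Step 3 (Echo chains).}
Conditionally on the past, an echo has expected size $|\xi|\cdot\av\xi^{-1}=O(1)$. Second moments would leave a factor $|\xi|$, so we work in $L^1$. The sum over all echo chains is then an integrable random function which does not depend on the solution.

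\texttt{Step 4 (Closing in finite regularity).}
Passing between this $L^1$ estimate and the energy estimate loses finitely many derivatives. For $|k|\le\av t^3$ the loss is a fixed power of $t$, which the decay of the field absorbs. For $|k|>\av t^3$, the smoothing in the Poisson equation for $\Phi$ makes the coupling integrable in time.

\subsection{Organization of the paper}
Section~\ref{sec:local} contains the deterministic estimates. Section~\ref{sec:walk} studies the frequency characteristics, and Section~\ref{sec:linear} the linearized equation. Theorem~\ref{thm:main} is proved in Section~\ref{sec:nonlinear}. Constants $c,C$ are deterministic and may depend on $N,\varphi,\kappa$ and the law of $R$. Constants $C_*$ may also depend on the realization.

\section{Rotating transport and local solutions}\label{sec:local}

In this section $R$ is any continuous path. A change of variables gives
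\[
\hat\varrho_k(t)=\hat g(t,k,X_k(t)),\qquad\hat E_k=-i\kappa|k|^{-2}k\,\hat\varrho_k.
\]
The embedding $H^2(\R^3_\eta)\subset L^\infty$ yields
\begin{equation}\label{eq:trace}
\sum_k\sup_\eta\av{k,\eta}^{2r}|\hat g(k,\eta)|^2\le C\|g\|_r^2,\qquad\text{so that}\quad\|\Lambda^r\hat\varrho\|_{\ell^2}\le C\|g\|_r.
\end{equation}
Since $\dot X_\ell=R^T\ell$, the Fourier transform of \eqref{eq:profile} is
\[
\partial_t\hat g(k,\eta)=-\kappa\sum_{\ell\ne0}\frac{\hat\varrho_\ell}{|\ell|^2}\,\dot X_\ell\cdot(\eta-X_k)\bigl[\hat g(k-\ell,\eta-X_\ell)+\delta_{k\ell}\,\hat\mu(\eta-X_\ell)\bigr].
\]
Integrating in time and setting $\eta=X_k(t)$, we obtain
\begin{equation}\label{eq:volterra}
\hat\varrho_k(t)+\int_0^tK_k(t,s)\hat\varrho_k(s)\dd s=S_k(t),
\end{equation}
where
\begin{align}
K_k(t,s)&=\kappa|k|^{-2}\,\dot X_k(s)\cdot Y_k(t,s)\,\hat\mu(Y_k(t,s)),\label{eq:K}\\
S_k(t)&=\hat f_{\rm in}(k,X_k(t))\notag\\
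&\quad-\kappa\sum_{\ell\ne0}\int_0^t\frac{\hat\varrho_\ell(s)}{|\ell|^2}\,\dot X_\ell(s)\cdot Y_k(t,s)\,\hat g\bigl(s,k-\ell,X_k(t)-X_\ell(s)\bigr)\dd s.\label{eq:S}
\end{align}
Let $G_k$ be the resolvent kernel, that is, the continuous solution of
\begin{equation}\label{eq:G}
G_k(t,s)+\int_s^tK_k(t,r)G_k(r,s)\dd r=-K_k(t,s).
\end{equation}
Then \eqref{eq:volterra} is equivalent to
\begin{equation}\label{eq:solved}
\hat\varrho_k(t)=S_k(t)+\int_0^tG_k(t,s)S_k(s)\dd s.
\end{equation}

\begin{proposition}\label{prop:local}
For mean-zero $f_{\rm in}\in\cH^N$, equation \eqref{eq:profile} has a unique maximal solution in $L^\infty_{\rm loc}([0,T_*);\cH^N)\cap C([0,T_*);\cH^{N-1})$. If $T_*<\infty$, then $\|g\|_N$ is unbounded on $[0,T_*)$. For $3\le r\le N$,
\begin{equation}\label{eq:energy}
\|g(t)\|_r\le e^{CI(t)}\Bigl(\|f_{\rm in}\|_r+C\int_0^t\av s\|\Lambda^r\hat E\|_{\ell^2}(1+\|g\|_3)\dd s\Bigr),
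\end{equation}
where $I(t)=\int_0^t\av s\|\Lambda\hat E\|_{\ell^1}\dd s$. For $0\le r\le N-1$,
\begin{equation}\label{eq:dtg}
\|\partial_tg\|_r\le C\av t\|\Lambda^r\hat E\|_{\ell^1}(1+\|g\|_{r+1}).
\end{equation}
\end{proposition}

\begin{proof}
Write \eqref{eq:profile} as $\partial_tg+\mathbf a\cdot\nabla_{x,v}(g+\mu)=0$, where
\[
\mathbf a=\sum_{\ell\neq0}\mathbf a_\ell\,e^{i\theta_\ell\cdot(x,v)},\qquad\theta_\ell=(\ell,X_\ell),\qquad\mathbf a_\ell=(-AR^T\hat E_\ell,\,R^T\hat E_\ell).
\]
We have $\av{\theta_\ell}=\Lambda_\ell$ and $|\mathbf a_\ell|\le\av t|\hat E_\ell|$, which gives \eqref{eq:dtg}. Also $\theta_\ell\cdot\mathbf a_\ell=0$, so $\mathbf a$ is divergence-free. For $r\ge1$,
\[
\bigl|\av{\zeta+\theta}^r-\av\zeta^r\bigr||\zeta|+\av{\zeta+\theta}^r\le C\bigl(\av\theta\av\zeta^r+\av\theta^r\av\zeta\bigr).
\]
Take $L^2_\eta$ norms first, and then apply Young's inequality in $k$. Since $\av k^{-2}\in\ell^2(\Z^3)$,
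\[
\|[\av\nabla^r,\mathbf a\cdot\nabla]h\|_{L^2}+\|\mathbf ah\|_{H^r}\le C\av t\bigl(\|\Lambda\hat E\|_{\ell^1}\|h\|_{H^r}+\|\Lambda^r\hat E\|_{\ell^2}\|h\|_{H^3}\bigr).
\]
We use this in the $H^r$ energy estimate for
\[
(\partial_t+\mathbf a\cdot\nabla)(v^\alpha g)=(\mathbf a\cdot\nabla v^\alpha)g-v^\alpha\mathbf a\cdot\nabla\mu,\qquad|\alpha|\le2.
\]
The last term has $H^r$ norm at most $C\av t\|\Lambda^r\hat E\|_{\ell^2}$. Gr\"onwall's inequality gives \eqref{eq:energy}. This derivation treats $E$ as given, so it is justified by smoothing $E$ and $f_{\rm in}$ in the linear transport equation.

Now iterate that linear equation, computing $E$ from the previous iterate. By \eqref{eq:trace} and \eqref{eq:energy}, the iterates are bounded in $\cH^N$ on a time interval whose length depends only on bounds for the initial norm and the initial time. If $\mathbf a,\mathbf a'$ come from $g,g'$, the same convolution estimate gives
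\[
\|(\mathbf a-\mathbf a')\cdot\nabla(h+\mu)\|_3\le C\av t\|g-g'\|_3(1+\|h\|_6).
\]
The iteration is therefore a contraction in $\cH^3$ on a shorter interval of the same kind. This proves existence, uniqueness and the continuation criterion. Continuity in $\cH^{N-1}$ follows by interpolation.
\end{proof}

\section{Transience of the frequency characteristics}\label{sec:walk}

From now on $R$ is admissible. Let $\cF_n=\sigma(R(t):t\le n)$ for integers $n\ge0$, and let
\[
\E_s=\E[\,\cdot\mid\cF_{\lceil s\rceil}],\qquad s\ge0.
\]
In this section the wave vector $k$ ranges over $\R^3$.

\subsection{Characteristics and nondegeneracy}
The profile frequency $\eta$ corresponds at time $t$ to the physical frequency
\begin{equation}\label{eq:char}
\xi(t)=R(t)\bigl(\eta-X_k(t)\bigr).
\end{equation}
The map $\xi(s)\mapsto\xi(t)$ is a rigid motion, and $|\xi(t)|$ is Lipschitz in $t$ with constant $|k|$. For continuous $B$ we have $\dot\xi=\xi\times B-k$. By (H1), the map $\xi(n)\mapsto\xi(n+1)$ is independent of $\cF_n$ and has the law of
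\[
\xi\mapsto O(\xi-b),\qquad O=R(1),\quad b=X_k(1).
\]

\begin{lemma}\label{lem:nondeg}
If $z\in\R^3$ and $O(z-b)=z$ almost surely, then $z=0$ and $k=0$. If $\mathsf C$ is a traceless symmetric matrix and $O^T\mathsf CO=\mathsf C$ almost surely, then $\mathsf C=0$.
\end{lemma}

\begin{proof}
By continuity, each identity holds for all paths in the support, and hence for the paths $R^\lambda$ generated by $B_0+\lambda\beta$ in (H2). Let $\xi^\lambda$ be the characteristic with $\xi^\lambda(0)=z$. Differentiating $\xi^\lambda(1)=z$ at $\lambda=0$ gives
\[
\int_0^1R^0(t)^T\bigl(\xi^0(t)\times\beta(t)\bigr)\dd t=0.
\]
This extends to all $\beta\in L^2$, so $\xi^0\equiv0$ on $[0,1]$. Thus $z=0$, and the equation for $\xi^0$ gives $k=0$.

For the second claim, let $\Omega(\beta)v=v\times\beta$ and $\mathsf C(t)=R^0(t)\mathsf CR^0(t)^T$. Differentiating $R^\lambda(1)\mathsf CR^\lambda(1)^T=\mathsf C$ gives $\int_0^1(R^0)^T[\Omega(\beta),\mathsf C(t)]R^0\dd t=0$ for all $\beta\in L^2$. Hence $\mathsf C$ commutes with every skew-symmetric matrix. It is then a multiple of the identity, and so it vanishes.
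\end{proof}

\subsection{A bounded Poisson correction}

\begin{lemma}\label{lem:poisson}
There are $L_0\ge1$ and $c_1,C_1>0$, uniform for $k$ in compact subsets of $\R^3\setminus\{0\}$, such that for each $L\ge L_0$ there is a smooth function $m=m_{k,L}$ with
\begin{gather}
\tfrac12\av{\xi/L}^{-1}\le m(\xi)\le3\av{\xi/L}^{-1},\qquad|m(\xi)-1|\le C_1L^{-2}\av\xi^2,\label{eq:m-size}\\
\E\,m(O(\xi-b))\le m(\xi)-c_1L^{-2}\av{\xi/L}^{-7/2}.\label{eq:m-drift}
\end{gather}
\end{lemma}

\begin{proof}
In a Hilbert space, a vector fixed by the expectation of a random linear isometry is fixed almost surely, by strict convexity. Lemma~\ref{lem:nondeg} with $k=0$ therefore shows that $I-\E O^T$ is invertible. Define $z_0$ and $d$ by
\[
z_0-\E O^Tz_0=\E b,\qquad d=z_0-O^Tz_0-b.
\]
Then $d$ is bounded and linear in $k$, and $\E d=0$. In the variable $\zeta=\xi-z_0$, one step is $\zeta\mapsto O(\zeta+d)$. Put $\Sigma=\E\,d\otimes d$ and $\varsigma=\frac13\operatorname{tr}\Sigma$. If $\varsigma=0$, then $O(z_0-b)=z_0$ almost surely, and so $k=0$. Thus $\varsigma$ is a positive definite quadratic form in $k$. By the second part of Lemma~\ref{lem:nondeg}, there is a unique traceless symmetric solution of
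\begin{equation}\label{eq:corrector}
\mathsf C-\E\,O^T\mathsf CO=\tfrac12(\Sigma-\varsigma I).
\end{equation}

Let $\psi(z)=2\av z^{-1}-\av z^{-3/2}$. We have $\av z^{-1}\le\psi\le2\av z^{-1}$, $|\psi-1|\le C|z|^2$ and $|\nabla^j\psi|\le C_j\av z^{-1-j}$. In three dimensions,
\[
\Delta\psi=-6\av z^{-5}-\tfrac34\av z^{-7/2}+\tfrac{21}4\av z^{-11/2}\le-\tfrac34\av z^{-7/2}.
\]
With $\psi_L=\psi(\cdot/L)$, set
\[
m(\xi)=\psi_L(\zeta)+\mathsf C:\nabla^2\psi_L(\zeta).
\]
The bounds \eqref{eq:m-size} hold for large $L$. Since $\psi_L$ is radial,
\[
m(O(\xi-b))=\psi_L(\zeta+d)+(O^T\mathsf CO):\nabla^2\psi_L(\zeta+d).
\]
Expand in $d$ and use $\E d=0$ and \eqref{eq:corrector}. This gives
\[
\E\,m(O(\xi-b))-m(\xi)\le\tfrac\varsigma2\Delta\psi_L(\zeta)+CL^{-3}\av{\zeta/L}^{-4}.
\]
For large $L$, the first term absorbs the second, and \eqref{eq:m-drift} follows.
\end{proof}

\subsection{Conditional occupation and escape estimates}

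\begin{proposition}\label{prop:green}
For every unit vector $e$, every $s\ge0$ and every $\cF_{\lceil s\rceil}$-measurable $z\in\R^3$,
\begin{equation}\label{eq:green}
\E_s\int_s^\infty\av{Y_e(t,s)-z}^{-7/2}\dd t\le\frac C{\av z}.
\end{equation}
Moreover, there is an almost surely finite $\Gamma$ such that
\begin{equation}\label{eq:escape}
\av t\le\Gamma\,\Lambda_k(t)^8\qquad\text{for all }t\ge0,\ k\in\Z^3_*.
\end{equation}
\end{proposition}

\begin{proof}
Apply Lemma~\ref{lem:poisson} on the unit sphere with $L=L_0$. The characteristic with $\eta=X_e(s)+z$ satisfies $|\xi(t)|=|Y_e(t,s)-z|$. Summing \eqref{eq:m-drift} along it gives
\[
\E_s\sum_{n\ge\lceil s\rceil}\av{\xi(n)}^{-7/2}\le Cm(\xi(\lceil s\rceil))\le C\av z^{-1}.
\]
Since $\av{\xi(t)}$ is comparable to $\av{\xi(\lceil t\rceil)}$, this proves \eqref{eq:green}.

Next take $\eta=0$, so that $|\xi(t)|=|X_e(t)|$. The sequence $m(\xi(n))$ is a positive supermartingale. By \eqref{eq:m-size}, \eqref{eq:m-drift} and Jensen's inequality, its mean satisfies $a_{n+1}\le a_n-ca_n^{7/2}$. Hence $a_{n+1}^{-5/2}\ge a_n^{-5/2}+c$, and $a_n\le Cn^{-2/5}$. The maximal inequality yields
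\[
\Prob\Bigl(\inf_{t\ge n}|X_e(t)|\le r\Bigr)\le Cr\,n^{-2/5},\qquad r\ge1.
\]
If $\Lambda_k(t)\le n^{1/8}$, then $|k|\le n^{1/8}$ and $|X_{k/|k|}(t)|\le n^{1/8}/|k|$. The probability that this occurs for some $k\in\Z^3_*$ and some $t\ge n$ is thus at most
\[
C\sum_{0<|k|\le n^{1/8}}|k|^{-1}n^{1/8-2/5}\le Cn^{-1/40}.
\]
The Borel--Cantelli lemma along $n=2^j$ proves \eqref{eq:escape} for large $t$. For bounded $t$ we use $\Lambda_k\ge1$.
\end{proof}

We record how conditional estimates compose. Let $\mathcal A(t,k;s,\ell)\ge0$, $s\le t$, be a jointly measurable random kernel which is $\cF_{\lceil t\rceil}$-measurable for each choice of its arguments. Put
\[
(\mathcal Ay)_k(t)=\sum_{\ell\ne0}\int_0^t\mathcal A(t,k;s,\ell)y_\ell(s)\dd s,\qquad\|y\|_{L^1}=\sum_{k\ne0}\int_0^\infty|y_k(t)|\dd t.
\]
Let $\kn{\mathcal A}$ be the least constant such that $\E_s\sum_k\int_s^\infty\mathcal A(t,k;s,\ell)\dd t\le\kn{\mathcal A}$ almost surely, for each $s$ and $\ell$. Call $y\ge0$ adapted if $y_k(t)$ is $\cF_{\lceil t\rceil}$-measurable. Then $\mathcal Ay$ is adapted, and Tonelli's theorem and the tower property give
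\begin{equation}\label{eq:compose}
\E\|\mathcal Ay\|_{L^1}\le\kn{\mathcal A}\,\E\|y\|_{L^1},\qquad\kn{\mathcal A\mathcal A'}\le\kn{\mathcal A}\,\kn{\mathcal A'}.
\end{equation}

\section{Linear Landau damping}\label{sec:linear}

The aim of this section is a conditional bound on $G_k$. Until its last subsection, $k\in\Z^3_*$ is fixed and constants may depend on $k$. We write $(\cdot,\cdot)$ and $\|\cdot\|$ for the inner product and norm of $L^2(\R^3_v)$. A function of $\xi$ also denotes the associated Fourier multiplier.

\subsection{A symmetrizer}
Let $P$ be the orthogonal projection onto $\varphi$, and set
\[
M=\bigl(I+\kappa|k|^{-2}\|\varphi\|^2P\bigr)^{1/2}=I+aP.
\]
By \eqref{eq:mu}, $M$ is invertible, and it commutes with rotations. Suppose first that $B$ is continuous. Then $f=e^{ik\cdot x}\varphi h$ solves the linearization of \eqref{eq:VP} whenever
\[
\partial_th+(v\times B)\cdot\nabla_vh+i(k\cdot v)M^2h=0,
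\]
and its density coefficient is $(h,\varphi)$. The unknown $u=Mh$ satisfies
\begin{equation}\label{eq:u}
\partial_tu+(v\times B)\cdot\nabla_vu+iHu=0,\qquad H=M(k\cdot v)M=k\cdot v+V.
\end{equation}
Here $V=a\bigl(P(k\cdot v)+(k\cdot v)P\bigr)$ is self-adjoint and $V=\Pi V\Pi$, where $\Pi$ is the orthogonal projection onto the span of $\varphi$ and $(k\cdot v)\varphi$. The conserved quantity $\|u\|^2$ is the classical free energy.

For a general continuous path $R$, define the free propagator by $\widehat{\Uf(t,s)u}\,(\xi(t))=\hat u(\xi(s))$ along \eqref{eq:char}. Define the full propagator by
\begin{equation}\label{eq:duhamel}
U(t,s)=\Uf(t,s)-i\int_s^t\Uf(t,r)VU(r,s)\dd r.
\end{equation}
We omit the second argument when it is zero. In the interaction picture,
\[
Z(t)=\Uf(t)^*U(t),\qquad\dot Z=-iV_tZ,\qquad V_t=\Uf(t)^*V\Uf(t).
\]
Thus $U$ is unitary and depends strongly continuously on $R$ in the locally uniform topology. By (H1), the process $U(n+\cdot,n)$ is independent of $\cF_n$ and has the law of $U$.

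The datum $h(s)=-i\kappa|k|^{-2}(k\cdot v)\varphi$ satisfies $\widehat{\varphi h}(\xi)=-\kappa|k|^{-2}(k\cdot\xi)\hat\mu(\xi)$. Its free evolution has density $-K_k(t,s)$, so the density of its linearized evolution solves \eqref{eq:G}. Consequently
\begin{equation}\label{eq:G-formula}
G_k(t,s)=\frac{-i\kappa}{(1+a)|k|^2}\bigl(U(t,s)[(k\cdot v)\varphi],\varphi\bigr).
\end{equation}
This identity extends from smooth to continuous paths $R$ by approximation.

\begin{lemma}\label{lem:locality}
Let $0\le t\le T$. In Fourier variables, $Z(t)-I$ has an integral kernel bounded by $C_{T,q}\av\xi^{-q}\av{\xi'}^{-q}$ for every $q$. If $\omega(\xi)=\av{(\xi-z)/L}^p$ with $z\in\R^3$, $L\ge1$ and $p\in\R$, then
\begin{equation}\label{eq:slow}
\bigl\|\av\xi^2\bigl(\omega Z(t)\omega^{-1}-Z(t)\bigr)\av\xi^2\bigr\|_{L^2\to L^2}\le C_{T,p}L^{-1}.
\end{equation}
The constants are independent of the path, of $z$ and of $L$.
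\end{lemma}

\begin{proof}
We have
\[
Z(t)-I=-i\int_0^tV_r\dd r-\int_0^t\!\!\int_0^rV_rZ(r)Z(r')^*V_{r'}\dd r'\dd r.
\]
Each $V_r$ is a sum of two rank-one operators. Their factors are fixed Schwartz functions of $\xi$, composed with rigid motions that move the origin by at most $|k|T$. Since $Z$ is unitary, the kernel bound follows. Conjugation by $\omega$ multiplies the kernel by $\omega(\xi)/\omega(\xi')$, and
\[
|\omega(\xi)/\omega(\xi')-1|\le C_pL^{-1}\av{\xi-\xi'}^{|p|+1}.
\]
Estimating the Hilbert--Schmidt norm gives \eqref{eq:slow}.
\end{proof}

\subsection{Absence of trapped states}

\begin{lemma}\label{lem:rage}
For integers $T\ge1$, let $Q_T=\E\int_0^TU(t)^*\Pi U(t)\dd t$. Then $T^{-1}\|Q_T\|_{L^2\to L^2}\to0$ as $T\to\infty$.
\end{lemma}

\begin{proof}
The map $\Psi(Q)=\E\,U(1)^*QU(1)$ is a contraction on the Hilbert--Schmidt operators. The operator $Q_1$ is nonnegative with trace $2$, and $Q_T=\sum_{j<T}\Psi^j(Q_1)$. By the mean ergodic theorem, $Q_T/T$ converges in Hilbert--Schmidt norm to a self-adjoint fixed point $Q_\infty$ of $\Psi$. Strict convexity gives $U(1)^*Q_\infty U(1)=Q_\infty$ almost surely, and hence for every path in the support. Suppose that $Q_\infty\ne0$. The spectral projection $\mathsf P$ of a nonzero eigenvalue has finite rank and commutes with all these operators $U(1)$.

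Let $U_\lambda(t)$ be the propagator for $B_0+\lambda\beta$, with $\beta\in\mathcal B$ and $|\lambda|$ small. By \eqref{eq:duhamel}, it maps the Schwartz space onto itself, and $U_\lambda(t)u$ is continuous in $(\lambda,t)$ in that space. Put
\[
\mathsf P_t=U_0(t)\mathsf PU_0(t)^*,\qquad J_j=-(v\times e_j)\cdot\nabla_v.
\]
For Schwartz functions $u,u'$, the quantity $(\mathsf P_tU_\lambda(t)u,U_\lambda(t)u')$ takes the same value at $t=0$ and $t=1$. Integrating its derivative gives
\[
\lambda\sum_{j=1}^3\int_0^1(\beta(t)\cdot e_j)\bigl[(\mathsf P_tJ_jU_\lambda u,U_\lambda u')+(\mathsf P_tU_\lambda u,J_jU_\lambda u')\bigr]\dd t=0.
\]
Divide by $\lambda$ and let $\lambda\to0$. Since $\mathcal B$ has dense span, each bracket vanishes at $\lambda=0$ for every $t\in[0,1]$. Therefore $(\mathsf P_tJ_ju,u')+(\mathsf P_tu,J_ju')=0$ for all Schwartz $u,u'$. The $J_j$ generate the rotations, so $\mathsf P_t$ commutes with rotations. Its range can then contain only spherical harmonics of degree at most $\operatorname{rank}\mathsf P$.

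Take $u\ne0$ in the range of $\mathsf P$, and let $u(t)=U_0(t)u$. Let $n$ be the largest degree that occurs in $u(t)$ for some $t\in[0,1]$, and let $u_n(t)$ be the component of that degree. The function $u(t)$ solves \eqref{eq:u} with $B=B_0$ in distributions, and the rotation term preserves degrees. Hence $Hu(t)$ has no component of degree $n+1$.

If $n=0$, then $Hu=(k\cdot v)Mu$ has pure degree one. It must vanish, so $u=0$. If $n\ge1$, then $Vu$ has no component of degree $n+1$, and therefore neither has $(k\cdot v)u_n$. On almost every sphere about the origin, $u_n$ is the restriction of a homogeneous harmonic polynomial $p$ of degree $n$. The condition says that $|v|^2$ divides $(k\cdot v)p$. But $|v|^2$ is irreducible in three variables and divides no nonzero harmonic polynomial. Thus $u_n(t)=0$ for all $t\in[0,1]$. Both cases give a contradiction, so $Q_\infty=0$.
\end{proof}

\subsection{The corrected free energy}
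Let $m=m_{k,L}$ be as in Lemma~\ref{lem:poisson}, and put $\chi=\av{\xi/L}^{-7/4}$. Note that $\av\xi^{-2}\le\chi$.

\begin{lemma}\label{lem:drift}
There are an integer $T\ge1$, a number $L\ge L_0$ and $c_2>0$ such that, for all $u\in L^2$,
\begin{equation}\label{eq:drift}
\E\bigl(mU(T)u,U(T)u\bigr)\le(mu,u)-2c_2\|\chi u\|^2.
\end{equation}
\end{lemma}

\begin{proof}
We begin with one time step. Set $m^+(\xi)=m(O(\xi-b))$ and $w=(Z(1)-I)u$. Since $\|u+w\|=\|u\|$,
\[
\bigl(mU(1)u,U(1)u\bigr)=(m^+u,u)+2\operatorname{Re}\bigl((m^+-1)u,w\bigr)+\bigl((m^+-1)w,w\bigr).
\]
By \eqref{eq:m-size}, $|m^+-1|\le CL^{-2}\av\xi^2$. The last two terms are therefore bounded by
\[
CL^{-2}\bigl(\|\chi u\|+\|\av\xi^4w\|\bigr)\|\av\xi^4w\|.
\]
Moreover $w=-i\int_0^1\Uf(t)^*VU(t)u\dd t$, so $\|\av\xi^4w\|\le C\int_0^1\|\Pi U(t)u\|\dd t$. We take expectations and use \eqref{eq:m-drift} and Young's inequality. Applying the result conditionally at the times $0,\dots,T-1$ and summing, we find
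\begin{equation}\label{eq:summed}
\begin{split}
\E\bigl(mU(T)u,U(T)u\bigr)\le(mu,u)&-\frac{c_1}{2L^2}\sum_{j<T}\E\|\chi U(j)u\|^2\\
&+\frac{C_2}{L^2}\,\E\int_0^T\|\Pi U(t)u\|^2\dd t,
\end{split}
\end{equation}
with $c_1,C_2$ independent of $T$ and $L$.

Let $t\le T$. By \eqref{eq:slow}, $\|\chi Z(t)u-Z(t)\chi u\|\le C_TL^{-1}\|\chi u\|$. Along a characteristic, $|\chi(\xi(t))/\chi(\xi(0))-1|\le C_TL^{-1}$. Since the range of $\Pi$ consists of Schwartz functions, the operator $\Pi\Uf(t)(\chi^{-1}-1)$ has norm at most $C_TL^{-1}$. These three facts give
\begin{align*}
\|\chi U(t)u\|&\ge(1-C_TL^{-1})\|\chi u\|,\\
\|\Pi U(t)u\|&\le\|\Pi U(t)\chi u\|+C_TL^{-1}\|\chi u\|.
\end{align*}
For $L$ large in terms of $T$, the right side of \eqref{eq:summed} is thus at most
\[
(mu,u)-L^{-2}\bigl(\tfrac14c_1T-2C_2\|Q_T\|-C_TL^{-2}\bigr)\|\chi u\|^2.
\]
By Lemma~\ref{lem:rage}, we can fix $T$ with $2C_2\|Q_T\|\le c_1T/8$. We then take $L$ large.
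\end{proof}

\begin{proposition}\label{prop:weighted}
For every $p\ge0$ and every deterministic $u\in H^p(\R^3)$,
\[
\E\int_0^\infty\av{X_k(t)}^{2p}\,|(U(t)u,\varphi)|^2\dd t\le C_p\|u\|_{H^p}^2.
\]
\end{proposition}

\begin{proof}
Fix $T$ and $L$ as in Lemma~\ref{lem:drift}. For $L'\ge1$, let
\[
\omega_t(\xi)=\av{(\xi+R(t)X_k(t))/L'}^p.
\]
This weight is centered on the characteristic issued from the origin. Rigid motions preserve distances, so $\omega_t\Uf(t,s)=\Uf(t,s)\omega_s$. Set $u_n=\omega_{nT}U(nT)u$. Let $\Uf_n$ and $Z_n$ be the operators $\Uf(T)$ and $Z(T)$ for the path restarted at time $nT$. By \eqref{eq:slow},
\[
u_{n+1}=\Uf_n(Z_n+\mathcal R_n)u_n,\qquad\|\av\xi^2\mathcal R_n\av\xi^2\|_{L^2\to L^2}\le C/L'.
\]
The operator $(\Uf_n)^*m\Uf_n$ is a multiplier bounded by $3$. Lemma~\ref{lem:locality} also gives $\|\av\xi^{-2}Z_nu_n\|\le C\|\av\xi^{-2}u_n\|$. Hence the terms of $(mu_{n+1},u_{n+1})$ that contain $\mathcal R_n$ are bounded by $C\|\chi u_n\|^2/L'$. We apply \eqref{eq:drift} conditionally to the remaining term. For large $L'$,
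\[
\E\bigl[(mu_{n+1},u_{n+1})\mid\cF_{nT}\bigr]\le(mu_n,u_n)-c_2\|\chi u_n\|^2.
\]
Since $m\ge0$, summation gives $\E\sum_n\|\chi u_n\|^2\le C\|u\|_{H^p}^2$.

Let $nT\le t\le(n+1)T$. By Lemma~\ref{lem:locality}, the Fourier transform of $U(t,nT)^*\varphi$ is bounded by $C_q\av\xi^{-q}$ for every $q$. Also $\av{X_k(t)}^p\le C\av\xi^p\omega_{nT}(\xi)$ for all $\xi$. It follows that
\[
\av{X_k(t)}^p|(U(t)u,\varphi)|=\av{X_k(t)}^p\bigl|\bigl(U(nT)u,U(t,nT)^*\varphi\bigr)\bigr|\le C\|\chi u_n\|.
\]
Squaring, integrating in $t$ and summing in $n$ completes the proof.
\end{proof}

\subsection{A conditional estimate for the resolvent}

\begin{proposition}\label{prop:resolvent}
The kernel
\[
\cG(t,k;s,\ell)=\delta_{k\ell}\,(1+|Y_k(t,s)|)^N|G_k(t,s)|
\]
satisfies $\kn\cG<\infty$.
\end{proposition}

\begin{proof}
For $k\in\Z^3_*$ we have $|Y_k|\ge|Y_{k/|k|}|$. Hence \eqref{eq:green} gives
\begin{equation}\label{eq:occupation}
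\E_s\int_s^\infty\av{Y_k(t,s)}^{-4}\dd t\le C
\end{equation}
uniformly in $k$. By \eqref{eq:K},
\[
(1+|Y_k|)^N|K_k|\le C|k|^{-1}\av{Y_k}^{-4},
\]
again uniformly in $k$. Choose $k_0$ so that, on the modes $|k|>k_0$, the kernel on the left has $\kn{\,\cdot\,}\le1/2$. The weight $(1+|Y|)^N$ is submultiplicative, and $Y_k(t,s)=Y_k(t,r)+Y_k(r,s)$. The Neumann series for \eqref{eq:G} and \eqref{eq:compose} then bound the contribution of these modes by $1$.

Finitely many modes remain. Fix one, and let $n=\lceil s\rceil$. On $[s,n]$, both $G_k$ and $Y_k$ are bounded. By \eqref{eq:duhamel}, the function $U(n,s)[(k\cdot v)\varphi]$ is $\cF_n$-measurable and has $H^{N+2}$ norm at most $C$. For the path restarted at $n$, the vector $X_k(t)$ is replaced by $R(n)Y_k(n+t,n)$. Proposition~\ref{prop:weighted} with $p=N+2$ and \eqref{eq:G-formula} therefore give
\[
\E_s\int_s^\infty\av{Y_k(t,s)}^{2N+4}|G_k(t,s)|^2\dd t\le C.
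\]
We conclude by \eqref{eq:occupation} and the Cauchy--Schwarz inequality.
\end{proof}

\section{Echo chains and nonlinear stability}\label{sec:nonlinear}

\subsection{A random majorant}
The echoes will be bounded by the kernel
\[
\cK(t,k;s,\ell)=\frac{|Y_k(t,s)|}{|k|}\,\av{k-\ell}^{-4}\av{X_k(t)-X_\ell(s)}^{-5}.
\]
For $R\equiv I$, its integral in $t$ is unbounded in $s$. The next lemma shows that the fluctuation removes this growth.

\begin{lemma}\label{lem:echo}
We have $\kn\cK<\infty$.
\end{lemma}

\begin{proof}
Let $e=k/|k|$ and $z=(X_\ell(s)-X_k(s))/|k|$, which is $\cF_{\lceil s\rceil}$-measurable. Then $X_k(t)-X_\ell(s)=|k|(Y_e(t,s)-z)$ and $|Y_e|\le\av z\av{Y_e-z}$. Since $|k|\ge1$,
\[
\cK(t,k;s,\ell)\le\av{k-\ell}^{-4}\,\av z\,\av{Y_e(t,s)-z}^{-4}.
\]
By \eqref{eq:green}, the conditional expectation of the time integral is at most $C\av{k-\ell}^{-4}$. This is summable in $k$.
\end{proof}

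Fix a deterministic $\vartheta>0$ with $\vartheta(1+\kn\cG)\kn\cK\le1/2$, and define
\begin{equation}\label{eq:majorant}
y^0_k(t)=\av t^{-2}|k|^{-4},\qquad\cT=\vartheta(I+\cG)\cK,\qquad\bar y=\sum_{j\ge0}\cT^j(I+\cG)y^0.
\end{equation}
By \eqref{eq:compose}, $\E\|\bar y\|_{L^1}\le2(1+\kn\cG)\|y^0\|_{L^1}<\infty$. Hence $\Xi=\|\bar y\|_{L^1}$ is almost surely finite.

\subsection{Full nonlinear stability}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Fix a realization for which $\Gamma$ in \eqref{eq:escape} and $\Xi$ are finite. The rest of the argument is deterministic. We may assume $\eps>0$. For the solution of Proposition~\ref{prop:local}, set
\[
w_k(t)=\av t^{-3}|k|^{-5}\Lambda_k(t)^N,\qquad y_k=w_k|\hat\varrho_k|,\qquad\mathcal D(T)=\sum_{k\ne0}\int_0^Ty_k\dd t.
\]
By \eqref{eq:trace},
\begin{equation}\label{eq:crude}
y_k(t)\le C\|g(t)\|_N\,y_k^0(t).
\end{equation}
Thus $\mathcal D$ is finite and continuous on $[0,T_*)$. Suppose that
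\begin{equation}\label{eq:bootstrap}
\mathcal D(T)\le\delta
\end{equation}
for some $T<T_*$, where $\delta\in[\eps,1]$ will be chosen below. Until that choice, the constants $C_*$ depend on the realization only through $\Gamma$, and are independent of $T,\delta,\eps$.

We first estimate the profile. By \eqref{eq:escape} and $|k|\le\Lambda_k$, for real $j,r\ge0$,
\begin{equation}\label{eq:convert}
\av t^j\Lambda_k^r|\hat E_k|=|\kappa|\av t^{j+3}|k|^4\Lambda_k^{r-N}y_k\le C_*y_k\qquad\text{if }8j+r+28\le N.
\end{equation}
Taking $j=1$ and $r=N-36$ gives
\[
I(T)\le\int_0^T\av t\|\Lambda^{N-36}\hat E\|_{\ell^1}\dd t\le C_*\delta.
\]
Hence \eqref{eq:energy} and Gr\"onwall's inequality yield
\begin{equation}\label{eq:low}
\|g(t)\|_{N-36}\le C_*\delta,\qquad t\le T.
\end{equation}
At the top order, we use the definition of $y_k$ for $|k|\le\av t^3$ and \eqref{eq:trace} for $|k|>\av t^3$. This gives
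\[
\av t\|\Lambda^N\hat E\|_{\ell^2}\le C\av t^{16}\sum_ky_k+C\av t^{-2}\|g\|_N.
\]
The last coefficient is integrable in time. By \eqref{eq:energy}, \eqref{eq:low} and Gr\"onwall's inequality,
\begin{equation}\label{eq:high}
\|g(t)\|_N\le C_*\delta\av t^{16},\qquad t\le T.
\end{equation}

We next estimate the source \eqref{eq:S}. By \eqref{eq:trace}, the initial datum contributes at most $C_3\eps y_k^0(t)$ to $w_k|S_k|$, with $C_3$ deterministic. In the nonlinear term, put $\zeta=(k-\ell,X_k(t)-X_\ell(s))$. Since $|\dot X_\ell|=|\ell|$, the integrand, including the factor $\kappa$, is bounded by
\[
|\hat E_\ell(s)|\,|Y_k(t,s)|\,|\hat g(s,\zeta)|.
\]
We split the weight using $\Lambda_k(t)^N\le C\av\zeta^N+C\Lambda_\ell(s)^N$.

The part with $\av\zeta^N$ is the transport term. We use $|Y_k(t,s)|\le|k|t$, \eqref{eq:trace} and \eqref{eq:high}. Its contribution to $w_k|S_k|$ is at most
\[
C_*\delta\,y_k^0(t)\int_0^t\av s^{16}\|\hat E(s)\|_{\ell^1}\dd s\le C_*\delta^2y_k^0(t).
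\]
The last step is \eqref{eq:convert} with $j=16$ and $r=0$, and this is where we need $N\ge156$.

The part with $\Lambda_\ell(s)^N$ is the reaction term. For $s\le t$,
\[
\av t^{-3}|k|^{-5}\Lambda_\ell(s)^N|\hat E_\ell(s)|\le|\kappa|\frac{|\ell|^4}{|k|^5}\,y_\ell(s)\le C\frac{\av{k-\ell}^4}{|k|}\,y_\ell(s).
\]
By \eqref{eq:trace} and \eqref{eq:low},
\[
|\hat g(s,\zeta)|\le C_*\delta\av{k-\ell}^{-8}\av{X_k(t)-X_\ell(s)}^{-5}.
\]
This part therefore contributes at most $C_*\delta(\cK y)_k(t)$. Altogether,
\begin{equation}\label{eq:source}
w|S|\le(C_3\eps+C_*\delta^2)\,y^0+C_*\delta\,\cK y\qquad\text{on }[0,T].
\end{equation}

Now set $\delta=(1+4C_3\Xi)\eps$. Choose $\eps_*$, depending only on $\Gamma$, $\Xi$ and deterministic constants, so that $\eps\le\eps_*$ implies
\[
\delta\le1,\qquad C_*\delta^2\le C_3\eps,\qquad C_*\delta\le\vartheta,
\]
with $C_*$ as in \eqref{eq:source}. For $s\le t$ we have $w_k(t)\le(1+|Y_k(t,s)|)^Nw_k(s)$. Hence \eqref{eq:solved} gives $y\le(I+\cG)(w|S|)$, and so
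\[
y\le2C_3\eps\,(I+\cG)y^0+\cT y\qquad\text{on }[0,T].
\]
The operator $\cT$ is positive and involves only earlier times. Iterating, we obtain $y\le2C_3\eps\bar y+\cT^jy$ on $[0,T]$ for every $j$. By \eqref{eq:crude}, the remainder is at most $C\sup_{t\le T}\|g(t)\|_N\,\cT^jy^0$. It tends to zero in $L^1$, because the series \eqref{eq:majorant} converges. Therefore
\[
\mathcal D(T)\le2C_3\Xi\,\eps\le\delta/2.
\]

This improves \eqref{eq:bootstrap}. Since $\mathcal D(0)=0$, continuity shows that \eqref{eq:bootstrap} holds for all $T<T_*$. Then \eqref{eq:high} and the continuation criterion give $T_*=\infty$, and \eqref{eq:low} is assertion (i).

The first bound in (ii) follows from (i) and \eqref{eq:trace}. Together with \eqref{eq:escape}, it gives
\[
\|E(t)\|_{L^\infty}\le C_*\eps\sum_{k\ne0}|k|^{-4}\Lambda_k(t)^{-(N-39)}\le C_*\eps\av t^{-(N-39)/8}.
\]
Finally, let $0\le r\le N-37$. We combine \eqref{eq:dtg}, assertion (i), and \eqref{eq:convert} with $j=1+(N-36-r)/8$. This yields
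\[
\int_t^\infty\|\partial_sg\|_r\dd s\le C_*\av t^{-(N-36-r)/8}\,\|y\|_{L^1}\le C_*\eps\av t^{-(N-36-r)/8}.
\]
Thus $g(t)$ converges at the stated rate. Its limit belongs to $\cH^{N-36}$ by (i), which proves (iii).
\end{proof}

\end{document}
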